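\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lm}[prop]{Lemma}
\newenvironment{proof}{\noindent{\bf Proof}\hspace{0.3cm}}{\hfill\rule{6pt}{6pt}\par\vspace{0.4cm}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}

\begin{document}
\title{Newton strata and Schubert classes\\ on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $S$ be the special fibre, over $k=\bar{\mathbf F}_p$, of a Shimura variety of Hodge type at an odd prime $p$ of hyperspecial level. The isogeny type of the $p$-divisible group, with its extra structure, divides $S$ into Newton strata $N_b$. For principally polarized abelian surfaces these are the loci where the formal Brauer group has a given height. They were studied by van der Geer and Katsura \cite{GK}, and the two proper closed strata have the classes $(p-1)\lambda_1$ and $(p-1)(p^2-1)\lambda_2$, cf.\ also \cite{G}.

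For abelian surfaces the Newton strata are unions of Ekedahl--Oort strata, and the classes of the latter are now known on every $S$ (\cite{EG}, \cite{WZ}). In general the two stratifications are different, and much less is known about the Newton strata. Their classes are tautological, as noted in \cite{WZ}. Van der Geer and Harashita \cite{GH} determined the class of the supersingular locus of $\mathcal A_g$ up to a factor, and found the factor for $g\le 4$. If the group of $S$ is not split at $p$, there is a further difficulty: a Newton stratum then usually has components of several kinds, with different classes.

In this paper we determine, for every $S$ and every Newton stratum, the space spanned by the classes of these components. If $S$ is proper, we also determine all relations among the tautological classes on the closed stratum. In both questions a Newton stratum behaves exactly like a union of Schubert varieties in the compact dual.

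The results are as follows. Let $G$ be the group of $S$ at $p$, let $\sigma$ be the Frobenius, and let $\mu$ be the minuscule cocharacter of $S$. The compact dual $G/P$ has Schubert varieties $\Omega_\lambda$, indexed by the Weyl group orbit $W\mu$. Their classes $s_\lambda$ form a basis of $V_\Q=CH^*_\Q(G/P)$, and the Chern classes of the automorphic bundles define the tautological homomorphism $\tau:V_\Q\to CH^*_\Q(S)$. For a $\sigma$-orbit $i$ of simple roots, let $\omega_i$ be the sum of the corresponding fundamental weights. With $\nu_b$ the Newton point of $b$, we set
$$
n_i(\lambda)=\langle\omega_i,\mu-\lambda\rangle,\qquad
n_i(b)=\lceil\langle\omega_i,\mu-\nu_b\rangle\rceil .
$$
We write $n(\lambda)$ and $n(b)$ for these vectors of integers and compare them entry by entry. The closure of $N_b$ has a natural decomposition
$$
\bar N_b=Z_1\cup\dots\cup Z_r ,
$$
in which each $Z_j$ is a union of irreducible components. There is one $Z_j$ for each orbit of the group $J_b$ of quasi-isogenies on the set of irreducible components of the Rapoport--Zink space (see Section 3).

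\medskip
{\bf Theorem A.} {\sl There is a basis $z_1,\dots,z_r$ of the vector space
$$
\bigoplus_{n(\lambda)=n(b)}\Q\, s_\lambda
$$
such that $[Z_j]=\tau(z_j)$ in $CH^*_\Q(S)$. If $S$ is proper, the cohomology classes of $Z_1,\dots,Z_r$ are linearly independent.}
\medskip

For a closed union $N$ of Newton strata, let $\Omega(N)$ be the union of the Schubert varieties $\Omega_\lambda$ such that $n(\lambda)\ge n(b)$ for some stratum $N_b\subset N$.

\medskip
{\bf Theorem B.} {\sl Assume that $S$ is proper. A class $\tau(v)$ vanishes in the $\ell$-adic cohomology of $N$ if and only if $v$ vanishes on $\Omega(N)$. Hence the tautological ring of $N$ is isomorphic to $\HH^*(\Omega(N))$. The class $\tau(v)$ vanishes in the cohomology of $S\setminus N$ if and only if $v$ is a linear combination of classes of Schubert varieties contained in $\Omega(N)$.}
\medskip

For example, take a unitary Shimura variety of signature $(a,c)$ at an inert prime, with $ac$ even. Then the components of the supersingular locus span exactly the Schubert classes of the self-complementary partitions in the $a\times c$ rectangle. We do not compute the coefficients of the individual $z_j$ in the Schubert basis.

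The proof has two parts. In Section 4 we show that any isogeny invariant condition forces the vanishing of a set of tautological classes which is a sum of weight spaces for the dual group. Here we use the correspondences introduced by Xiao and Zhu \cite{XZ}, and we compute their effect on tautological classes. In Section 5 we find out which weight space belongs to $N_b$. For this we use the Hodge--Tate period map of Caraiani and Scholze \cite{CS}, together with the rational Schubert varieties familiar from the theory of period domains, cf.\ \cite{Or}.

The closest earlier result is that of \cite{XZ}. When the basic locus has half the dimension of $S$, Xiao and Zhu show that its components are independent in cohomology for general Satake parameters. For the quaternionic case see also \cite{TX}. Theorem A implies that $r$ is the number of $\lambda$ with $n(\lambda)=n(b)$. This formula was conjectured by Chen and Zhu and proved in \cite{ZZ} and \cite{Ni}. We use only the upper bound for $r$ due to Hamacher and Viehmann \cite{HV}.

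\section{Preliminaries}

Cohomology has coefficients in $\bar\Q_\ell$, with $\ell\ne p$, unless other coefficients are indicated. We omit Tate twists. Let $G$ be a reductive group over $\Z_p$, with a maximal torus $T$ and opposite Borel subgroups $B,B^-$ containing it. Let $\mu$ be a dominant minuscule cocharacter of $T$ over $W(k)$, and let $M$ be its centralizer. We denote by $K=L^+G$ the positive loop group and by $\Gr=LG/K$ the Witt vector affine Grassmannian \cite{Zhu}. The orbit $\Gr_\mu=K\mu(p)K/K$ is the perfection of a flag variety $G_k/P$, where $P$ has Levi factor $M$. We set
$$
V=\HH^*(\Gr_\mu)=V_\Q\otimes\bar\Q_\ell,\qquad R=\HH^*(BG).
$$
Then $\HH^*_K(\Gr_\mu)=\HH^*(BM)$, and $V$ is the quotient of this ring by the ideal generated by $R^{>0}$.

The $T$-fixed points of $G/P$ are indexed by $W\mu$. Let $\Omega_\lambda$ (resp.\ $\Omega^\lambda$) be the closure of the $B$-orbit (resp.\ $B^-$-orbit) of $\lambda$, and let $s_\lambda$ (resp.\ $s^\lambda$) be its class. The $s_\lambda$ and the $s^\lambda$ are dual bases of $V$, and $s^\lambda=s_{w_0\lambda}$ with $w_0$ the longest element of $W$.

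We take the fundamental weights in the rational span of the roots, and we call $n(\lambda)$ the {\sl type} of $\lambda$. The codimension of $\Omega_\lambda$ is $|n(\lambda)|=\sum_i n_i(\lambda)$. We set
$$
V(n)=\bigoplus_{n(\lambda)=n}\bar\Q_\ell\, s_\lambda .
$$
Two elements of $W\mu$ have the same type if and only if they have the same image in the coinvariants $X_*(T)_\sigma$. Since $w_0$ commutes with $\sigma$, grouping the $s^\lambda$ by type gives the same collection of subspaces.

\begin{lm}\label{lm:ideal}
Let $I\subset V$ be an ideal which is a sum of spaces $V(n)$. If $0\ne V(n)\subset I$, then $V(n')\subset I$ for all $n'\ge n$.
\end{lm}
\begin{proof}
Let $e_i$ be the $i$-th unit vector. We call $n\to n+e_i$ a step if there exist $\lambda$ of type $n$ and a simple root $\alpha\in i$ with $\langle\alpha,\lambda\rangle=1$. By Chevalley's formula the product of $s_\lambda$ with an ample class then contains $s_{\lambda-\alpha^\vee}$ with a non-zero coefficient. So $V(n)\subset I$ implies $V(n+e_i)\subset I$.

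It remains to join two types $n=n(\lambda)$ and $n'=n(\lambda')$, with $n\le n'$ and $n\ne n'$, by steps. The $\sigma$-average $\delta$ of $\lambda-\lambda'$ is a positive combination of the simple coroots in the orbits $i$ with $n_i<n'_i$. We have $(\delta,\delta)>0$ for an invariant inner product. Hence one of these orbits satisfies $\sum_{\alpha\in i}\langle\alpha,\lambda-\lambda'\rangle>0$. Thus for some $\alpha\in i$ we have $\langle\alpha,\lambda\rangle=1$ or $\langle\alpha,\lambda'\rangle=-1$. In the first case $n\to n+e_i$ is a step, and in the second case $n'-e_i\to n'$ is a step. We conclude by induction on $|n'|-|n|$.
\end{proof}

Let $Y$ be the perfection of a $k$-scheme of finite type. A {\sl shtuka} on $Y$ is a $K$-torsor $\E$, together with an isomorphism $\varphi:\sigma^*\E[1/p]\to\E[1/p]$ of the associated $LG$-torsors, such that $\varphi(\sigma^*\E)$ has position $\mu$ relative to $\E$. Locally $\varphi=g\sigma$ with $g\in K\mu(p)K$. Every geometric point of $Y$ then has an isogeny class in the finite ordered set $B(G,\mu)$. The pair $(\E,\varphi(\sigma^*\E))$ defines a morphism $Y\to[K\backslash\Gr_\mu]$.

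\begin{lm}\label{lm:taut}
The induced homomorphism $\HH^*_K(\Gr_\mu)\to\HH^*(Y)$ is zero on $R^{>0}$. It therefore defines a homomorphism $\tau_Y:V\to\HH^*(Y)$.
\end{lm}
\begin{proof}
Since $\mu(p)$ centralizes $M$, two torsors in position $\mu$ have the same characteristic classes. So for $f\in R$ we have $f(\E)=f(\sigma^*\E)=(\Fr^*f)(\E)$. On $R^{2j}$ the map $\Fr^*$ is $p^j$ times an automorphism of finite order. Hence $1-\Fr^*$ is invertible on $R^{>0}$.
\end{proof}

For a subset $\Sigma\subset B(G,\mu)$ we define an ideal of $V$ by
$$
I_G(\Sigma)=\left\{v\in V:
\begin{array}{l}
\tau_Y(v)=0\ \text{for every $Y$ and every shtuka on $Y$}\\
\text{all of whose isogeny classes lie in }\Sigma
\end{array}\right\}.
$$
We shall mainly use $\Sigma_b=\{b'\in B(G,\mu): b'\not\le b\}$.

\section{The Newton Strata}

Every shtuka is locally of the form $g\mu(p)\sigma$ with $g\in K$. The changes of trivialization which preserve this form make up the connected group
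$$
H=\{h\in K:\ \mu(p)\sigma(h)\mu(p)^{-1}\in K\},
$$
which acts by $g\mapsto h^{-1}g\,\mu(p)\sigma(h)\mu(p)^{-1}$. Let $K_m$ be the $m$-th congruence subgroup of $K$. We fix $m$ so large that the isogeny class of $g\mu(p)\sigma$ depends only on the image of $g$ in $\bar K=K/K_m$, cf.\ \cite{Va}. We set
$$
\cS_G=[\,\bar K/(H/K_{m+1})\,].
$$
A shtuka on $Y$ gives a morphism $Y\to\cS_G$, and $\tau_Y$ factors through $\HH^*(\cS_G)$. The isogeny classes $\le b$ form a closed substack $\cS_G^{\le b}$.

Up to a gerbe with connected unipotent band, $\cS_G$ is the perfection of the smooth stack of truncated $(G,\mu)$-displays. We take cycle classes on this smooth model. We have isomorphisms
\begin{equation}\label{eq:chow}
V_\Q\cong CH^*_\Q(\cS_G),\qquad V\cong \HH^*(\cS_G),
\end{equation}
cf.\ \cite{Br}, \cite{WZ}. Indeed, up to unipotent groups $\cS_G$ is the quotient of $G_k$ by $M$ acting through twisted conjugation. Its cohomology is the quotient of $\HH^*(BM)$ by the regular sequence $f-\Fr^*f$, where $f$ runs through polynomial generators of $R$.

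Now suppose that $(G,\mu)$ comes from a Shimura variety $S$ as in the introduction. The perfection of $S$ carries a shtuka for which $\sigma^*\E$ is the torsor of crystalline frames. We normalize $\mu$, up to sign the Hodge cocharacter, to be the type of this shtuka. We use the following known facts.
\begin{itemize}
\item[(S1)] For $b\in B(G,\mu)$ the stratum $N_b$ is non-empty and of pure codimension $|n(b)|$. Its closure is the union of the $N_{b'}$ with $b'\le b$ (\cite{Ha}, \cite{KMS}).
\item[(S2)] The morphism from $S$ to the stack of truncated displays is smooth and surjective (\cite{IKY}, \cite{GM} and \cite[\S8]{MY}; cf.\ also \cite[\S7.2]{XZ}).
\item[(S3)] The affine Deligne--Lusztig variety
$$
X_\mu(b)=\{hK\in\Gr:\ h^{-1}b\sigma(h)\in K\mu(p)K\}
$$
is equidimensional. The $\sigma$-centralizer $J_b$ of $b$ has at most $\dim V(n(b))$ orbits on the set of its irreducible components (\cite[Theorem 1.4 and \S3]{HV}).
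\end{itemize}
Here $X_\mu(b)$ is the perfection of the reduced Rapoport--Zink space.

By (S1) and (S2) the substack $\cS_G^{\le b}$ has pure codimension $|n(b)|$, and the points of class $b$ are dense in it. Let $z_1,\dots,z_r\in V_\Q$ be the classes of its irreducible components, and let $Z_1,\dots,Z_r\subset S$ be the inverse images of these components. By (S2) the $Z_j$ are non-empty and reduced, and
\begin{equation}\label{eq:class}
[Z_j]=\tau(z_j)\quad\text{in } CH^*_\Q(S).
\end{equation}

\begin{lm}\label{lm:count}
The number $r$ is at most the number of $J_b$-orbits in {\rm (S3)}. In particular $r\le\dim V(n(b))$.
\end{lm}
\begin{proof}
The elements $h\in LG$ with $h^{-1}b\sigma(h)\in K\mu(p)$ form an $H$-torsor over $X_\mu(b)$. Since $H$ is connected, the part lying over an irreducible component is irreducible. The map $h\mapsto h^{-1}b\sigma(h)\mu(p)^{-1}$ is $J_b$-invariant, and it sends this torsor onto the locus of class $b$ in $\bar K$. So this locus is covered by irreducible sets, one for each orbit.
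\end{proof}

\begin{lm}\label{lm:support}
The part of degree $2|n(b)|$ of $I_G(\Sigma_b)$ is spanned by $z_1,\dots,z_r$.
\end{lm}
\begin{proof}
Let $U\subset\bar K$ be the open set where the isogeny class lies in $\Sigma_b$, and let $\mathcal U\subset\cS_G$ be the corresponding open substack. By (\ref{eq:chow}) and the localization sequence, the $z_j$ span the kernel of $V\to\HH^*(\mathcal U)$ in degree $2|n(b)|$. This kernel is contained in $I_G(\Sigma_b)$. We prove the opposite inclusion.

The torus $T$ embeds in $H$ by Teichm\"uller lifts. Each map $K/K_{j+1}\to K/K_j$ is a $T$-equivariant torsor under a perfect vector group on which $T$ acts linearly. Since $\bar K$ is affine and $T$ is linearly reductive, the projection $K\to\bar K$ has a $T$-equivariant section $s$. Then $s(g)\mu(p)\sigma$ is a $T$-equivariant shtuka on $U$.

Let $E$ be the perfection of $(\mathbf A^a\setminus 0)^{\dim T}$, with its free action of $T$. Our shtuka descends to the scheme $Y=(E\times U)/T$. For $a$ large we have $\HH^j(Y)=\HH^j_T(U)$ in all the degrees occurring in $V$. Moreover, $\HH^*(\mathcal U)\to\HH^*_T(U)$ is injective, because $T$ is a maximal torus of the connected group $H/K_{m+1}$. Hence $\tau_Y(v)=0$ implies that $v$ vanishes on $\mathcal U$.
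\end{proof}

\section{Isogeny Correspondences}

In this section $G$ and $\mu$ are arbitrary as in Section 2. We prove the following theorem.

\begin{thm}\label{th:stable}
For every $\Sigma\subset B(G,\mu)$ the ideal $I_G(\Sigma)$ is a sum of spaces $V(n)$.
\end{thm}

We use the geometric Satake equivalence of \cite{Zhu}. It identifies the category of $K$-equivariant perverse sheaves on $\Gr$, under convolution, with the category of representations of the dual group $\hat G$. The fibre functor is $\HH^*$. Its monoidal structure is the reduction modulo $R^{>0}$ of the K\"unneth isomorphism
$$
\HH^*_K(A_1*A_2)=\HH^*_K(A_1)\otimes_R\HH^*_K(A_2).
$$
The constant sheaf $A_\mu$ on $\Gr_\mu$, suitably shifted, corresponds to $V$, and $s^\lambda$ is a vector of weight $\lambda$ for the dual torus $\hat T$. Since $X_*(T)_\sigma$ is the character group of $\hat T^\sigma$, the $V(n)$ are the isotypic components of $V$ under $\hat T^\sigma$.

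For a sheaf $A$ in this category let $A'$ be its Frobenius twist. The Frobenius endomorphism of $\Gr$ gives isomorphisms $\Fr^*:\HH^*(A')\to\HH^*(A)$, compatible with convolution. For a morphism $\psi:A*A_\mu\to A_\mu*A'$ we set $E=\HH^*(A)$ and consider
$$
\psi_0=(1\otimes\Fr^*)\circ\HH^*(\psi):\ E\otimes V\longrightarrow V\otimes E .
$$
We denote by $u_\psi=\Tr_E(\psi_0)\in\End(V)$ its partial trace.

\begin{lm}\label{lm:traces}
The endomorphisms $u_\psi$, with $A$ simple, span $\prod_n\End(V(n))$.
\end{lm}
\begin{proof}
By Tannaka duality there is an automorphism $\theta$ of $\hat G$ such that $\Fr^*\circ g=\theta(g)\circ\Fr^*$ for all $A$ and all $g\in\hat G$. Frobenius permutes the semi-infinite orbits through $\sigma$. So $\theta$ preserves $\hat T$, and $\hat T^\theta=\hat T^\sigma$.

For $A$ simple, $\HH^*(A)$ has a basis given by Mirkovi\'c--Vilonen cycles. Hence for sufficiently divisible $e$ the $e$-th power of Frobenius acts on $\HH^j(A)$ by $p^{ej/2}$, up to a scalar independent of $j$. We apply this to the constituents of a faithful representation. It shows that a power $\theta^e$ is conjugation by $t^{\pm1}$, where $t=2\rho(p^{e/2})$ and $2\rho$ is the cocharacter of $\hat T$ which gives the cohomological grading. Since $2\rho$ is regular and $p^{e/2}$ is not a root of unity, the centralizer of $t$ is $\hat T$. Thus $\theta$ is semisimple and $\hat G^\theta=\hat T^\sigma$.

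Let $\hat G$ act on itself by $x\mapsto gx\theta(g)^{-1}$. As $\theta$ is semisimple, the orbit of $1$ is closed (\cite[\S9]{Bo}). It is isomorphic to $\hat G/\hat T^\sigma$. By complete reducibility, every equivariant morphism from this orbit to $\End(V)$ extends to an equivariant morphism $\hat G\to\End(V)$. So the values at $1$ of the latter morphisms make up
$$
\End(V)^{\hat T^\sigma}=\prod_n\End(V(n)).
$$
By the Peter--Weyl decomposition, these morphisms are spanned by the functions $x\mapsto\Tr_E((1\otimes x)\psi_0)$. Here $E$ is irreducible and $\psi_0:E\otimes V\to V\otimes E$ satisfies
$$
\psi_0\circ(g\otimes g)=(g\otimes\theta(g))\circ\psi_0 .
$$
By the Satake equivalence these $\psi_0$ are exactly the maps which come from morphisms $\psi$.
\end{proof}

\begin{prop}\label{prop:operator}
Let $A$ be simple. Then $u_\psi$ maps $I_G(\Sigma)$ into itself.
\end{prop}
\begin{proof}
We first replace $A$ by a smooth variety. We take a Demazure resolution of the support of $A$ and induce it from the Iwahori subgroup to $K$. This gives a $K$-equivariant morphism $\pi:D\to\Gr$, where $D$ is the perfection of an iterated $\mathbf P^1$-bundle over a flag variety. By the decomposition theorem a shift of $A$ is an equivariant direct summand of $\pi_*\bar\Q_\ell$. Let $\iota$ and $\varrho$ be the inclusion and the projection, and let $D'$ and $\iota'$ be the Frobenius twists of $D$ and $\iota$.

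Consider the convolution varieties
$$
D_1=D\,\tilde\times\,\Gr_\mu,\qquad D_2=\Gr_\mu\,\tilde\times\,D',
$$
with their maps $\pi_1,\pi_2$ to $\Gr$. The composite $\Psi=(1*\iota')\circ\psi\circ(\varrho*1)$ is an equivariant morphism $\pi_{1*}\bar\Q_\ell\to\pi_{2*}\bar\Q_\ell$. Since $\varrho\iota=1$, the partial trace of
$$
(1\otimes\Fr^*)\circ\HH^*(\Psi):\ \HH^*(D)\otimes V\longrightarrow V\otimes\HH^*(D)
$$
is again $u_\psi$.

The morphism $\Psi$ is given by an equivariant Borel--Moore class $q$ on $Q=D_1\times_{\Gr}D_2$, and $\HH^*(\Psi)$ is convolution with $q$, cf.\ \cite[\S8.6]{CG}. We may view $Q$ as the closed subscheme of $D\times D_2$ on which the two associated points of $\Gr$ are in position $\mu$. Then $q$ is an equivariant cohomology class on $D\times D_2$ with support in $Q$.

Let $v\in V$, and choose a lifting $\tilde v\in\HH^*_K(\Gr_\mu)$. Evaluating $\tilde v$ on the pair of points just mentioned, we get an equivariant class on $Q$. We write the image of the product $q\tilde v$ in $\HH^*(D\times D_2)=\HH^*(D)\otimes V\otimes\HH^*(D')$ as $\sum_j a_j\otimes v_j\otimes a'_j$. Then $\HH^*(\Psi)$ sends $a\otimes v$ to $\sum_j(\int_D aa_j)\,v_j\otimes a'_j$. Taking the partial trace we find
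\begin{equation}\label{eq:trace}
u_\psi(v)=\sum_j\Big(\int_D a_j\cdot\Fr^*a'_j\Big)\,v_j .
\end{equation}
All our varieties have cohomology in even degrees only. So the $a_j$, $v_j$, $a_j'$ have equivariant liftings, and in $\HH^*_K(D\times D_2)$ we have
\begin{equation}\label{eq:lift}
q\tilde v\equiv\sum_j\tilde a_j\,\tilde v_j\,\tilde a'_j\pmod{R^{>0}}.
\end{equation}

Now let $(\E,\varphi)$ be a shtuka on $Y$ with isogeny classes in $\Sigma$, and let $f:D(\E)\to Y$ be the associated bundle with fibre $D$. A point $y$ of $D(\E)$ determines a modification $\E_y$ of $\E$. Its image under the relative Frobenius $D(\E)\to D'(\sigma^*\E)$ determines the modification $\sigma^*\E_y$ of $\sigma^*\E$. We obtain a morphism
$$
\gamma:\ D(\E)\xrightarrow{\ (1,\Fr)\ }D(\E)\times_YD'(\sigma^*\E)\longrightarrow[K\backslash(D\times D_2)].
$$
By Lemma \ref{lm:taut} the pull-back $\gamma^*$ kills $R^{>0}$. The class $f_*(\tilde a_j\cdot\Fr^*\tilde a'_j)$ is the value on $\E$ of an element of $R$. By the same lemma it is equal to the constant term $\int_Da_j\cdot\Fr^*a'_j$ of that element. Hence (\ref{eq:trace}) and (\ref{eq:lift}) give
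\begin{equation}\label{eq:operator}
f_*\gamma^*(q\tilde v)=\tau_Y(u_\psi(v)).
\end{equation}

On the other hand, $C=\gamma^{-1}(Q)$ is the locus where $\varphi(\sigma^*\E_y)$ has position $\mu$ relative to $\E_y$. So $(\E_y,\varphi)$ is a shtuka on $C$. It is isogenous to the given one, and therefore its isogeny classes lie in $\Sigma$. The class $\gamma^*(q\tilde v)$ is the image of the product of $\gamma^*q\in\HH^*_C(D(\E))$ with $\tau_C(v)\in\HH^*(C)$. If $v\in I_G(\Sigma)$, then $\tau_C(v)=0$, and (\ref{eq:operator}) shows that $\tau_Y(u_\psi(v))=0$.
\end{proof}

A subspace of $V$ which is stable under $\prod_n\End(V(n))$ is a sum of spaces $V(n)$. So Theorem \ref{th:stable} follows from Lemma \ref{lm:traces} and Proposition \ref{prop:operator}.

\section{The Hodge--Tate Map}

In this section we assume that the integral model of $S$ is proper.

\begin{lm}\label{lm:injective}
The homomorphism $\tau_S:V\to\HH^*(S)$ is injective.
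\end{lm}
\begin{proof}
We have $\dim S=\dim G/P$, and the Hodge line bundle is ample with tautological class. So $\tau_S$ is non-zero in the top degree. By Poincar\'e duality every non-zero ideal of $V$ contains the part of top degree.
\end{proof}

Let $\mathfrak X$ be the analytic generic fibre over $\mathbf C_p$, and let $\mathfrak X_\infty\to\mathfrak X$ be the $G(\Z_p)$-torsor of trivializations of the Tate module with its tensors. We identify the flag variety $G/P$ over $\mathbf C_p$ with the orbit of $\mu(\xi)$ in the $B_{dR}^+$-Grassmannian, where $\xi$ is a uniformizer of $B_{dR}^+$. The position of the de Rham lattice relative to the \'etale lattice defines the Hodge--Tate map
$$
\pi_{HT}:\mathfrak X_\infty\longrightarrow G/P .
$$
It has the following properties (\cite[Theorem 2.1.3]{CS}; for the second see also \cite{PR} and \cite{DHKZ}).
\begin{itemize}
\item[(H1)] The homogeneous bundle and the automorphic bundle attached to a representation of $M$ have isomorphic pull-backs to $\mathfrak X_\infty$.
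\item[(H2)] Let $x$ be a geometric point of rank one of $\mathfrak X_\infty$ which specializes into $N_b$. Then the modification of the trivial $G$-bundle on the Fargues--Fontaine curve by the lattice $\pi_{HT}(x)$ is the bundle $\E_b$.
\end{itemize}
With our conventions an isocrystal of slope $d$ gives the bundle $\mathcal O(-d)$. The modification of $\mathcal O$ by the lattice $\xi^dB_{dR}^+$ is also $\mathcal O(-d)$.

\begin{lm}\label{lm:avoid}
Let $x$ be as in {\rm (H2)}. If $\pi_{HT}(x)\in\Omega^\lambda$, then $n(\lambda)\ge n(b)$.
\end{lm}
\begin{proof}
The point $\pi_{HT}(x)$ lies in the $B^-$-orbit of some $\lambda'$ with $n(\lambda')\le n(\lambda)$. Fix an orbit $i$, and choose a positive multiple $\chi$ of $\omega_i$ which is a character of $T$. It is dominant and defined over $\Q_p$. The irreducible representation $E$ of highest weight $\chi$ has a one-dimensional $B^-$-equivariant quotient of weight $\chi$, and this quotient is defined over $\Q_p$.

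The lattice in $E\otimes B_{dR}$ given by $\pi_{HT}(x)$ maps onto $\xi^{\langle\chi,\lambda'\rangle}B_{dR}^+$ in this quotient. Hence the vector bundle $\E_b(E)$ has a quotient line bundle of degree $-\langle\chi,\lambda'\rangle$. The smallest slope of $\E_b(E)$ is $-\langle\chi,\nu_b\rangle$. So we have $\langle\chi,\lambda'\rangle\le\langle\chi,\nu_b\rangle$, that is, $n_i(\lambda')\ge\langle\omega_i,\mu-\nu_b\rangle$. Since $n_i(\lambda')$ is an integer, the lemma follows.
\end{proof}

\begin{prop}\label{prop:vanishing}
Let $N$ be a closed union of Newton strata. Assume that $n(\lambda)\not\ge n(b)$ for every stratum $N_b\subset N$. Then $\tau_S(s^\lambda)$ vanishes in $\HH^*(N)$.
\end{prop}
\begin{proof}
A positive multiple of $s^\lambda$ is an integral polynomial in the Chern classes of homogeneous bundles attached to representations of $M$ over $W(k)$. Let $c$ be the same polynomial in the Chern classes of the corresponding automorphic bundles on the integral model.

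Let $\mathfrak T\subset\mathfrak X$ be the open tube of $N$, and let $\mathfrak T_\infty$ be its inverse image in $\mathfrak X_\infty$. By Lemma \ref{lm:avoid} no point of rank one of $\mathfrak T_\infty$ maps to $\Omega^\lambda$. As $\Omega^\lambda$ is Zariski closed, $\pi_{HT}$ maps all of $\mathfrak T_\infty$ into its complement, and there $s^\lambda$ vanishes. So by (H1) the class $c$ is zero in $\HH^*(\mathfrak T_\infty,\Z/\ell^a)$ for every $a$.

The kernel of $G(\Z_p)\to G(\mathbf F_p)$ is a pro-$p$ group. Averaging over it, we see that $\#G(\mathbf F_p)\cdot c$ is zero in $\HH^*(\mathfrak T,\Z/\ell^a)$. Since the integral model is smooth, a theorem of Berkovich \cite[Corollary 3.5]{Be} gives
$$
\HH^*(\mathfrak T,\Z/\ell^a)\cong\HH^*(N,\Z/\ell^a),
$$
compatibly with restriction from the integral model. Hence $c$ is a torsion class in $\HH^*(N,\Z_\ell)$.
\end{proof}

\begin{cor}\label{cor:weight}
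The class $z=z_1+\dots+z_r$ of $\cS_G^{\le b}$ is a non-zero element of $V(n(b))$.
\end{cor}
\begin{proof}
The class $\tau_S(z)=[\bar N_b]$ is non-zero, since $S$ is projective and $\bar N_b$ is not empty. If $n(\lambda)\not\ge n(b)$, then also $n(\lambda)\not\ge n(b')$ for all $b'\le b$. Proposition \ref{prop:vanishing} gives $\tau_S(zs^\lambda)=0$, so $zs^\lambda=0$ by Lemma \ref{lm:injective}. Therefore $z$ is a combination of the $s_\lambda$ with $n(\lambda)\ge n(b)$. By (S1) only those with $|n(\lambda)|=|n(b)|$ occur, and these have type $n(b)$.
\end{proof}

\section{The Non-compact Case}

We now drop the assumption that $S$ is proper. The next lemma replaces $S$ by a proper Shimura variety with the same local structure at $p$.

\begin{lm}\label{lm:compact}
There is a Shimura variety of Hodge type, with hyperspecial level at $p$ and proper integral model, whose local datum $(G',\mu')$ has the following properties. The centre of $G'$ is a torus, and
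$$
(G'^{\,\ad},\mu')\cong(G^\ad\times G^\ad,(\mu,0)).
$$
\end{lm}
\begin{proof}
Let $(\mathbf H,X)$ be the adjoint Shimura datum of $S$. Choose a real quadratic field $F$ in which $p$ splits and over which the $\Q$-simple factors of $\mathbf H$ remain simple. The group $\mathbf H_{\mathbf R}$ has a compact inner form. Inner forms of an adjoint group can be prescribed at finitely many places \cite{BH}. So there is an inner form $\mathbf H_1$ of $\mathbf H_F$ which is isomorphic to $\mathbf H_F$ at the places above $p$ and at the first real place, and which is compact at the second real place.

The group $\mathrm{Res}_{F/\Q}\mathbf H_1$, with $X$ placed on the first real factor, is an adjoint Shimura datum. By Deligne's criterion \cite[\S2.3]{De}, an adjoint datum is of abelian type if and only if its Dynkin diagram has a Galois-stable set of vertices which meets each non-compact component in a non-empty set of symplectic vertices. Such a set exists for $\mathbf H$, and its inverse image serves for the new datum. So the new datum is of abelian type.

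By \cite[Lemma 4.6.6]{Ki} it is the adjoint datum of a datum of Hodge type which is unramified at $p$ and whose centre is a torus. Every $\Q$-simple factor of $\mathrm{Res}_{F/\Q}\mathbf H_1$ has a compact real factor, so this group is anisotropic. Hence the integral model is proper \cite{MP}.
\end{proof}

The three pairs $(G,\mu)$, $(G^\ad,\mu)$ and $(G',\mu')$ have the same ring $V$, the same subspaces $V(n)$, and the same ordered set of isogeny classes. We identify them.

\begin{prop}\label{prop:contain}
For every $b\in B(G,\mu)$ and every $n\ge n(b)$ we have $V(n)\subset I_G(\Sigma_b)$.
\end{prop}
\begin{proof}
The first projection $G'\to G^\ad$ is smooth and surjective. So it induces a smooth surjection on the groups $\bar K$, for a common level $m$, and this surjection respects isogeny classes. Thus $\cS_{G^\ad}^{\le b}$ is equidimensional, and its class $z\in V$ is also the class of $\cS_{G'}^{\le b}$. By Corollary \ref{cor:weight}, applied to $G'$, it is a non-zero element of $V(n(b))$.

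The class $z$ vanishes on the complement of $\cS_{G^\ad}^{\le b}$, so it lies in $I_{G^\ad}(\Sigma_b)$. By Theorem \ref{th:stable} this ideal contains the whole space $V(n(b))$. By Lemma \ref{lm:ideal} it then contains $V(n)$ for all $n\ge n(b)$. Finally, a shtuka for $G$ gives a shtuka for $G^\ad$ with the same tautological classes. Hence $I_{G^\ad}(\Sigma_b)\subset I_G(\Sigma_b)$.
\end{proof}

\section{The Classes of the Newton Strata}

We can now prove the theorems of the introduction.

\begin{thm}\label{th:A}
For every $b\in B(G,\mu)$ the classes $z_1,\dots,z_r$ form a basis of $V(n(b))$. The $Z_j$ correspond bijectively to the $J_b$-orbits of irreducible components of $X_\mu(b)$. If $S$ is proper, the classes of the $Z_j$ are linearly independent in $\HH^*(S)$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:contain} and Lemma \ref{lm:support} the span of the $z_j$ contains $V(n(b))$. By Lemma \ref{lm:count} we have $r\le\dim V(n(b))$. So the $z_j$ form a basis of this space, and both inequalities in Lemma \ref{lm:count} are equalities. The irreducible sets in the proof of that lemma are therefore dense in distinct components, which gives the bijection. The last statement follows from (\ref{eq:class}) and Lemma \ref{lm:injective}.
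\end{proof}

Since the $z_j$ lie in $V_\Q$, this theorem and (\ref{eq:class}) give Theorem A.

\begin{thm}\label{th:B}
Assume that $S$ is proper, and let $N$ be a closed union of Newton strata. Let $\Lambda$ be the set of $\lambda\in W\mu$ with $n(\lambda)\ge n(b)$ for some $N_b\subset N$. Then
$$
\begin{array}{lcl}
\mathrm{Ker}\,[V\to\HH^*(N)]&=&\langle\, s^\lambda:\ \lambda\notin\Lambda\,\rangle,\\[2pt]
\mathrm{Ker}\,[V\to\HH^*(S\setminus N)]&=&\langle\, s_\lambda:\ \lambda\in\Lambda\,\rangle .
\end{array}
$$
In particular, the image of $V$ in $\HH^*(N)$ is isomorphic to $\HH^*(\Omega(N))$ as a graded ring.
\end{thm}
\begin{proof}
The first kernel contains the indicated classes by Proposition \ref{prop:vanishing}, and the second does so by Proposition \ref{prop:contain}. The product of a class which vanishes on $N$ with a class which vanishes on $S\setminus N$ is zero in $\HH^*(S)$. By Lemma \ref{lm:injective} the two kernels are therefore orthogonal in $V$. So the sum of their dimensions is at most $\dim V$, and both inclusions are equalities.

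The variety $\Omega(N)$ is the union of the $B$-orbits indexed by $\Lambda$. Hence $V\to\HH^*(\Omega(N))$ is surjective, and its kernel is spanned by the $s^\lambda$ with $\lambda\notin\Lambda$.
\end{proof}

This proves Theorem B. The following consequence holds whether or not $S$ is proper.

\begin{cor}
Let $Y\subset S$ be a complete subvariety which does not meet $\bar N_b$. Then
$$
\dim Y\le\max\{\,|n(\lambda)|:\ n(\lambda)\not\ge n(b)\,\}.
$$
In particular, if $\sigma$ permutes the simple roots transitively, then $\bar N_b$ meets every complete subvariety of dimension at least $\mathrm{codim}\,N_b$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:contain} the map $\tau_Y$ is zero in all codimensions above the stated maximum. It is non-zero in codimension $\dim Y$, because the Hodge line bundle is ample. If there is only one orbit of simple roots, the maximum is smaller than $|n(b)|$.
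\end{proof}

For abelian surfaces each $V(n)$ has dimension at most one, and Theorem \ref{th:A} recovers the two formulas of \cite{GK} up to their constants.

We end with the unitary group of signature $(a,c)$ at an inert prime. Here $G/P$ is a Grassmannian, and the Schubert classes are indexed by the partitions in the $a\times c$ rectangle. The simple roots correspond to the diagonals of the rectangle, and $\sigma$ acts on them by the rotation through $180^\circ$. The type of a partition counts its boxes on each orbit of diagonals.

For the supersingular class $b$, the number $n_i(b)$ is half the number of boxes of the rectangle on the orbit $i$, rounded up. If $ac$ is even, the partitions of type $n(b)$ are therefore the self-complementary ones. If $ac$ is odd, they are the ones obtained from their complement by adding the central box. In both cases
$$
r=\binom{\lfloor a/2\rfloor+\lfloor c/2\rfloor}{\lfloor a/2\rfloor}.
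$$
For signature $(3,3)$ all the strata are listed in the following table. The first column gives the lower half of the slopes, each of which is to be counted twice.

\bigskip
\noindent{\bf Table.}
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
slopes & codimension & $n(b)$ & Schubert classes spanned by the $z_j$\\
\hline
$0,\,0,\,0$ & $0$ & $(0,0,0)$ & $1$\\
\hline
$0,\,0,\,1/2$ & $1$ & $(0,0,1)$ & $s_{1}$\\
\hline
$0,\,1/2,\,1/2$ & $2$ & $(0,1,1)$ & $s_{2},\ s_{11}$\\
\hline
$1/4,\,1/4,\,1/2$ & $3$ & $(1,1,1)$ & $s_{3},\ s_{111}$\\
\hline
$1/3,\,1/3,\,1/3$ & $4$ & $(1,2,1)$ & $s_{31},\ s_{211}$\\
\hline
$1/2,\,1/2,\,1/2$ & $5$ & $(1,2,2)$ & $s_{32},\ s_{221}$\\
\hline
\end{tabular}
\end{center}

\end{document}
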